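\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[$t$-independent coefficients in every codimension]{Transversally independent coefficients in every codimension: square function bounds and the Dirichlet problem}
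\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $-\dv(|t|^{a+1-m}A\nabla)$, $-1<a<1$, on the complement of $\R^n$ in $\R^{n+m}$, or on the half-space when $m=1$. We prove that elliptic measure is $A_\infty$, and hence that the $L^p$ Dirichlet problem is solvable for large $p$, whenever $A$ is real, elliptic, independent of $t$ and merely measurable in $x$. This extends the theorem of Hofmann, Kenig, Mayboroda and Pipher to boundaries of any codimension and to the Caffarelli--Silvestre weights. The same holds for every elliptic matrix in the algebra generated by the $t$-independent and the Dahlberg--Kenig--Pipher coefficients. To our knowledge, this is new even for uniformly elliptic operators in the half-space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Dirichlet problem with $L^p$ data for operators with rough coefficients, in domains whose boundary may have any codimension. Let $n,m\ge1$ and $N=n+m$. Put $\Sp=S^{m-1}$ if $m\ge2$, and $\Sp=\{1\}$ if $m=1$. On
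\[
\Omega=\{X=(x,t)\in\R^n\times\R^m:\ t=r\theta,\ r>0,\ \theta\in\Sp\},\qquad\partial\Omega=\R^n,
\]
we consider
\begin{equation}\label{op}
L=-\dv\big(|t|^{a+1-m}A\nabla\big),\qquad -1<a<1,
\end{equation}
where $A$ is a real measurable $N\times N$ matrix, not necessarily symmetric, such that
\begin{equation}\label{ell}
A\xi\cdot\xi\ge\lambda|\xi|^2,\qquad|A\xi|\le\Lambda|\xi|\qquad(\xi\in\R^N)
\end{equation}
for some $0<\lambda\le1\le\Lambda$. A \emph{solution} is a weak solution of $Lu=0$ in $H^1_{\rm loc}(\Omega)$.

For $m=1$ and $a=0$ these are the uniformly elliptic operators in the half-space. For $m\ge2$ and $a=0$ they are the operators of David, Feneuil and Mayboroda \cite{DFM1}. For $m=1$ and $a\ne0$ they carry the weights of the Caffarelli--Silvestre extension \cite{CS}. In all cases there is an elliptic measure $\omega^X$ on $\R^n$ \cite{DFM3}.

When $m=1$ and $a=0$, two classical hypotheses make $\omega^X$ absolutely continuous: that $A$ be independent of $t$ \cite{HKMP}, and that $A$ satisfy the Dahlberg--Kenig--Pipher (DKP) condition \cite{KP}. We address two questions which, as far as we know, have remained open. Does $t$-independence suffice for the other values of $m$ and $a$? Can the two hypotheses be combined, for instance by adding a matrix of the first kind to one of the second?

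The first question is not a routine extension. After division by the weight, $L$ becomes
\begin{equation}\label{drift}
-\dv A\nabla-(a+1-m)\frac{(0,t)}{|t|^2}\cdot A\nabla .
\end{equation}
The first order term is scale invariant and satisfies no Carleson condition. Because of it, $t$-derivatives of solutions are no longer solutions. Moreover, if $m\ge2$, the natural candidate $|t|^{1-a}$ for the Green function is in general not a solution, even for constant $A$.

We answer both questions affirmatively. For a dyadic cube $Q\subset\R^n$ of side length $\ell(Q)$, let
\[
W_Q=\{(x,t)\in\Omega:\ x\in\operatorname{int}2Q,\ \ell(Q)/4<|t|<2\ell(Q)\}.
\]
Numbers $\beta_Q\ge0$ form a \emph{Carleson sequence} if $\sum_{Q\subset Q_0}\beta_Q^2|Q|\le C|Q_0|$ for all dyadic $Q_0$. A bounded function $b$ on $\Omega$ is \emph{of DKP type} if the numbers $\osc_{W_Q}b$ form a Carleson sequence. This is the oscillation form of the DKP condition, and it follows from the usual condition on $\nabla b$.

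\begin{definition}[Admissible coefficients]\label{adm}
A matrix $A$ satisfying \eqref{ell} is \emph{admissible} if there are
\begin{enumerate}
\item a function $b:\Omega\to\R^J$ of DKP type, for some finite $J$, and
\item real matrices $\cA(x,z)$, $x\in\R^n$, $z\in\R^{m+J}$, which satisfy \eqref{ell}, are measurable in $x$, and are smooth in $z$ with each $z$-derivative bounded on $\R^n\times\R^{m+J}$,
\end{enumerate}
such that the numbers $\esssup_{X\in W_Q}|A(X)-\cA(x,t/|t|,b(X))|$ form a Carleson sequence.
\end{definition}

Every $t$-independent matrix satisfying \eqref{ell} is admissible: take $\cA(x,z)=A(x)$. Constants below depend only on $n,m,a,J,\lambda,\Lambda$, $\sup|b|$, the two Carleson constants, and the bounds for the first $m+J+3$ derivatives of $\cA$ in $z$.

\begin{theorem}[Square function bound for bounded solutions]\label{cme}
Let $A$ be admissible. For every bounded solution $u$ and every cube $Q\subset\R^n$,
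\[
\int_{\{X\in\Omega:\ x\in Q,\ |t|<\ell(Q)\}}|\nabla u|^2\,|t|^{2-m}\,dX\le C\|u\|_\infty^2|Q|.
\]
\end{theorem}

Fix $\theta_0\in\Sp$. For a cube $Q$ with center $x_Q$ put $X_Q=(x_Q,\ell(Q)\theta_0)$, and let $N_*u(x)=\sup\{|u(y,t)|:|y-x|<|t|\}$.

\begin{theorem}[Absolute continuity and the Dirichlet problem]\label{main}
Let $A$ be admissible. Then $\omega^X$ is absolutely continuous with respect to Lebesgue measure, and there are $q>1$ and $C$ such that $k^X=d\omega^X/dx$ satisfies
\begin{equation}\label{rh}
\Big(\frac1{|Q|}\int_Q(k^{X_Q})^q\,dx\Big)^{1/q}\le\frac C{|Q|}\qquad\text{for every cube }Q.
\end{equation}
That is, $\omega\in A_\infty(dx)$. If $q'<p<\infty$ and $f\in L^p(\R^n)$, then $u(X)=\int f\,d\omega^X$ is a solution, it tends to $f$ non-tangentially almost everywhere, and $\|N_*u\|_p\le C_p\|f\|_p$.
\end{theorem}

The next two corollaries answer the second question and give the geometric form of the answer to the first.

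\begin{corollary}[Sums and products of the two classical classes]\label{alg}
Suppose that $A(X)=\sum_{j=1}^Jb_j(X)A_j(x)$ satisfies \eqref{ell}, where the matrices $A_j$ are real, bounded and measurable, and the real functions $b_j$ are of DKP type. Then Theorems \ref{cme} and \ref{main} hold for $A$.
\end{corollary}

\begin{corollary}[Lipschitz graphs]\label{graph}
Let $\Gamma$ be the graph of a Lipschitz map $\varphi:\R^n\to\R^m$, and let $A=A(x)$ satisfy \eqref{ell}. Let $D(X)$ be either $|t-\varphi(x)|$ or, for some $\alpha>0$, the regularized distance
\[
D_\alpha(X)=\Big(\int_\Gamma|X-Y|^{-n-\alpha}\,d\mathcal H^n(Y)\Big)^{-1/\alpha}.
\]
Then the elliptic measure of $-\dv(D^{a+1-m}A\nabla)$ in $\R^N\setminus\Gamma$ (above $\Gamma$ if $m=1$) belongs to $A_\infty(\mathcal H^n|_\Gamma)$.
\end{corollary}

For an example with $m=1$ and $a=0$, take $A=A_1(x)+\sin\big(\log\log(e+1/t)\big)A_2(x)$, with $A_1$ elliptic, $A_2$ small, and both rough. This matrix has no boundary trace, its $t$-derivative is not integrable, and it is not of DKP type. Corollary \ref{alg} applies to it.

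A related problem appears in the work of Bortz, Hofmann, Luna Garc\'ia, Mayboroda and Poggi \cite{BHLMP} on critical first order perturbations of $t$-independent operators. Their theorem needs the perturbation to be small and independent of $t$, so it does not cover \eqref{drift}. Our argument resembles theirs in three steps. One proves a square function bound without pointwise kernel estimates, so that complex coefficients are allowed. One passes it to higher transversal derivatives by energy estimates. Then one integrates by parts on slices, to trade rough tangential terms for terms that the square function controls.

We carry out these steps for the correctors of homogenization theory, with the resolvent parameter as the transversal variable. This shows that a $t$-independent matrix has an effective matrix at each location and scale, and that \emph{the effective matrices are of DKP type} (Lemma \ref{disc}). Since the estimate holds for complex coefficients, it is holomorphic in the matrix, and this makes it uniform over a finite dimensional family. A two-scale expansion then gives an approximate Green function.

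Several ideas are not ours. The basic analytic input is the solution of the Kato problem \cite{AHLMT}, which was first used in this way in \cite{HKMP}. Correctors with a mass term, heat averages of the flux and two-scale expansions are standard in homogenization \cite{GO,AKM}. Testing against a substitute for the Green function goes back to \cite{KP} and is developed in \cite{F1,F2}. The passage from Theorem \ref{cme} to Theorem \ref{main} is the argument of \cite{KKiPT}; see also \cite{DFM2,FP}.

Section \ref{s2} fixes notation and quotes known results. Section \ref{s3} contains the square function bounds on slices, and Section \ref{s4} the approximate Green function. Theorem \ref{cme} is proved in Section \ref{s5}, and the remaining statements in Section \ref{s6}.

We now place these results in the literature, beginning with $m=1$ and $a=0$. Dahlberg \cite{D} proved absolute continuity for the Laplacian in Lipschitz domains. It fails for general coefficients \cite{CFK}. For $t$-independent matrices it is due to Jerison and Kenig \cite{JK} in the symmetric case, to Kenig, Koch, Pipher and Toro \cite{KKoPT} in the plane, and to Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP} in general. Later work allows $A_2$ weights depending on $x$ \cite{HLM} and an antisymmetric part in $BMO$ \cite{HLMP,PPU}. All of these equations are invariant under translation in $t$.

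Some dependence on $t$ can be added. The $A_\infty$ property survives Carleson perturbations \cite{FKP} and multiplication of the matrix by a \emph{scalar} DKP function \cite{FP}. Ulmer \cite{U} replaces $t$-independence by $L^1$-type conditions on $\partial_tA$. Nystr\"om \cite{Ny} treats periodic coefficients that have a $t$-independent boundary trace. None of these results covers the example above.

For $m\ge2$, absolute continuity for $-\dv(D_\alpha^{1-m}\nabla)$ was proved on small Lipschitz graphs in \cite{DFM2}, and on uniformly rectifiable sets in \cite{DM,F1}. Carleson perturbations are treated in \cite{MP}. The theorems we know for variable matrices \cite{DFM2,FMZ,F2} impose Carleson conditions and a special structure on the last $m$ rows. Typically the lower right block must be close to a scalar DKP function times the identity. Theorem \ref{main} needs no such structure, and it allows all entries to be rough in $x$.

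Our results do not contain those of \cite{U,DM,F1}, nor the theorem in \cite{DFM2} in which the first $n$ rows are arbitrary. We obtain no explicit exponent $p$, and no single exponent works for all matrices \cite{KKoPT}. There is also no Neumann analogue: Mourgoglou \cite{Mo} recently gave counterexamples in both classical classes.

\section{Preliminaries}\label{s2}

The following conventions are used throughout.
\begin{itemize}
\item We write $t=r\theta$, $w=r^{a+1-m}$, and $d\mu=r^{1-m}dX=dx\,dr\,d\theta$. Thus $w\,dX=r^a\,d\mu$.
\item The standard basis of $\R^N$ is $e_1,\dots,e_N$. We regard $\nabla_xv$ as an $N$-vector whose last $m$ entries vanish. The operators $\dv_x$ and $\dv_t$ act on the first $n$ and the last $m$ entries. The dot product is bilinear.
\item Dyadic cubes are half-open. When $Q$ is understood, $\ell=\ell(Q)$. We put $Q^*=20Q$.
\item We write $Q\sim Q'$ if $W_Q\cap W_{Q'}\ne\emptyset$. In that case $\ell/4\le\ell(Q')\le4\ell$ and $Q'\subset Q^*$.
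\item We set $\|F\|_Q=\big((\ell|Q|)^{-1}\int_{W_Q}|F|^2\,d\mu\big)^{1/2}$.
\item We fix a smooth partition of unity $\{\psi_Q\}$ on $\Omega$, depending only on $(x,r)$, with $0\le\psi_Q\in C_c^\infty(W_Q)$ and $|\nabla^j\psi_Q|\le C_j\ell^{-j}$.
\item We fix $0\le\phi_Q\in C_c^\infty(Q)$ with $\int\phi_Q=1$ and $|\nabla\phi_Q|\le C\ell^{-n-1}$.
\item $H^{-1}_Q$ is the dual of $H^1_0(Q^*)$, the latter normed by $\ell\|\nabla\zeta\|_{L^2}$. Hence $\|Y\|_{H^{-1}_Q}\le C\|Y\|_{L^2(Q^*)}$ and $\|\dv_x\Xi\|_{H^{-1}_Q}\le\ell^{-1}\|\Xi\|_{L^2(Q^*)}$.
\end{itemize}

On each $W_Q$ the weight is comparable to a constant, so the interior estimates of Caccioppoli, Moser and Harnack hold. The boundary theory for \eqref{op} is a special case of \cite[Chapters 11, 12 and 15]{DFM3}; see \cite{DFM1} for $a=0$ and $m\ge2$. We need the following facts, which use only \eqref{ell}.

\begin{lemma}[Properties of elliptic measure]\label{em}
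There are $\alpha_0>0$ and $C$ with these properties.
\begin{enumerate}
\item Each $\omega^X$ is a Borel probability measure on $\R^n$, and $X\mapsto\omega^X(E)$ is a solution for every Borel set $E$. For $f\in C_c(\R^n)$, the function $\int f\,d\omega^X$ is a solution, continuous on $\overline\Omega$ and equal to $f$ on $\R^n$.
\item If $E\cap B(x,2\rho)=\emptyset$ and $|X-(x,0)|<\rho$, then
\[
\omega^X(E)\le C\big(|X-(x,0)|/\rho\big)^{\alpha_0}\,\omega^{(x,\rho\theta_0)}(E).
\]
\item If $Q\subset Q_0$ are cubes and $E\subset Q$, then $\omega^{X_{Q_0}}(E)\approx\omega^{X_{Q_0}}(Q)\,\omega^{X_Q}(E)$.
\end{enumerate}
\end{lemma}

By (1), (2) and Harnack's inequality, $\omega^{X_Q}(Q')\ge c$ for each dyadic child $Q'$ of $Q$. By (3), $\omega^{X_{Q_0}}$ is therefore doubling on the dyadic subcubes of $Q_0$.

\begin{theorem}[Kato square function estimate; \cite{AHLMT}, and \cite{CMM} for $n=1$]\label{kato}
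Let $L_0=-\dv M_0\nabla$ on $\R^n$, where $M_0$ is bounded and complex, and $\operatorname{Re}M_0\xi\cdot\bar\xi\ge c|\xi|^2$. Then
\[
\int_0^\infty\|s(1+s^2L_0)^{-1}\dv f\|_2^2\,\frac{ds}s\le C\|f\|_2^2\qquad(f\in L^2(\R^n;\mathbb C^n)),
\]
with $C$ depending only on $n$, $c$ and $\|M_0\|_\infty$.
\end{theorem}

This form follows from $\|L_0^{-1/2}\dv f\|_2\le C\|f\|_2$, which is dual to the Kato estimate for $L_0^*$, and from the quadratic estimate for maximal accretive operators.

\section{Square function bounds on slices}\label{s3}

Until the end of Section \ref{s5} we fix a dyadic cube $Q_0$ of side $R$ and a number $0<\eps<R$. No constant will depend on them. Let $\cF$ be the finite family of dyadic cubes with
\[
\eps/4\le\ell(Q)\le4R,\qquad2Q\cap2Q_0\ne\emptyset .
\]
Then $Q^*\subset100Q_0$ for $Q\in\cF$. Let $\T$ be the torus obtained from $100Q_0$. We identify functions on $\T$ with periodic functions on $\R^n$, and $\|\cdot\|$ denotes the norm of $L^2(\T)$.

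Let $\mathcal U$ be the open set of complex matrices $M\in L^\infty(\T;\mathbb C^{N\times N})$ at distance less than $\lambda/2$ from the real matrices satisfying \eqref{ell}. These matrices are uniformly elliptic in the complex sense, and $\mathcal U$ is invariant under transposition.

\subsection{Correctors}

For $M\in\mathcal U$, a unit vector $e\in\R^N$ and $s>0$, the Lax--Milgram lemma gives a unique \emph{corrector} $\chi_s=\chi_s^e\in H^1(\T)$ such that the \emph{flux} $\sigma_s=\sigma_s^e$ satisfies
\begin{equation}\label{corr}
\sigma_s=M(e+\nabla_x\chi_s),\qquad\dv_x\sigma_s=s^{-2}\chi_s .
\end{equation}
The corrector is linear in $e$, smooth in $s$ and holomorphic in $M$. A dot denotes $\partial_s$.

\begin{lemma}[Square function bound for the correctors]\label{lcorr}
For all $x\in\R^n$ and $s>0$,
\begin{equation}\label{uloc}
s^{-n}\int_{B(x,s)}\big(|\chi_s/s|^2+|\nabla_x\chi_s|^2\big)\le C .
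\end{equation}
Moreover,
\begin{equation}\label{sq1}
\int_0^{100R}\big(\|\chi_s/s\|^2+\|\dot\chi_s\|^2+\|s\dot\sigma_s\|^2\big)\frac{ds}s\le C|Q_0|.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $s^{-2}v-\dv_xM\nabla_xv=\dv_xf$ on $\R^n$, with $v$, $\nabla_xv$ and $f$ uniformly locally square integrable. Let $E$ be bounded and $\zeta=\exp(-c\dist(\cdot,E)/s)$. Testing with $\bar v\zeta$ and taking $c$ small gives
\begin{equation}\label{wt}
\int_{\R^n}\big(|v/s|^2+|\nabla_xv|^2\big)\zeta\le C\int_{\R^n}|f|^2\zeta .
\end{equation}
The choice $f=Me$, $E=B(x,s)$ proves \eqref{uloc}.

Next write $\chi_s=v_s+v_s'$, where $v_s\in H^1(\R^n)$ is the solution for $f=1_{300Q_0}Me$. Theorem \ref{kato} gives $\int_0^\infty\|v_s/s\|_{L^2(\R^n)}^2\,ds/s\le C|Q_0|$. The datum of $v_s'$ is bounded and vanishes on $300Q_0$. So \eqref{wt} with $E=100Q_0$ gives $\|v_s'/s\|_{L^2(100Q_0)}^2\le C(s/R)|Q_0|$ for $s\le100R$. This bounds the first term in \eqref{sq1}.

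Differentiating \eqref{corr} yields $s^{-2}\dot\chi_s-\dv_xM\nabla_x\dot\chi_s=2s^{-3}\chi_s$. The energy estimate on $\T$ gives $\|\dot\chi_s\|+s\|\nabla_x\dot\chi_s\|\le C\|\chi_s/s\|$. Since $\dot\sigma_s=M\nabla_x\dot\chi_s$, the other two terms follow.
\end{proof}

\subsection{The flux}

The bound for $s\dot\sigma_s$ in \eqref{sq1} does not allow us to integrate $\dot\sigma_s$ in $s$. The next identity supplies the missing cancellation.

\begin{lemma}[Integration by parts on slices]\label{ibp}
Let $\tilde\chi_s,\tilde\sigma_s$ be the corrector and flux of $M^T$ in a direction $\tilde e$. Then, as distributions on $\T$,
\[
\tilde e\cdot\dot\sigma_s=\dv_x\big(\dot\chi_s\tilde\sigma_s-\tilde\chi_s\dot\sigma_s\big)-2s^{-3}\chi_s\tilde\chi_s .
\]
\end{lemma}

\begin{proof}
We drop the index $s$. By \eqref{corr} for $M^T$, and by the $s$-derivative of \eqref{corr} for $M$,
\begin{align*}
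(\tilde e+\nabla_x\tilde\chi)\cdot\dot\sigma&=\tilde\sigma\cdot\nabla_x\dot\chi=\dv_x(\dot\chi\tilde\sigma)-s^{-2}\dot\chi\tilde\chi,\\
\nabla_x\tilde\chi\cdot\dot\sigma&=\dv_x(\tilde\chi\dot\sigma)-\tilde\chi\,(s^{-2}\dot\chi-2s^{-3}\chi).
\end{align*}
Subtract the second line from the first.
\end{proof}

\begin{proposition}[Square function bound for the flux]\label{flux}
Let $P_s=e^{s^2\Delta_x}$ and $y_s=P_s\sigma_s$. Then $\sigma_s=y_s+\dv_x\Xi_s$, componentwise, where
\[
\int_0^{100R}\big(\|s\nabla_xy_s\|^2+\|\Xi_s/s\|^2\big)\frac{ds}s\le C|Q_0|.
\]
\end{proposition}

\begin{proof}
Fix a basis vector $\tilde e$ and put
\[
\kappa(s)=\|\chi_s/s\|+\|\tilde\chi_s/s\|+\|\dot\chi_s\|+\|s\dot\sigma_s\|.
\]
By Lemma \ref{lcorr}, $\int_0^{100R}\kappa^2\,ds/s\le C|Q_0|$. By \eqref{uloc} we have, pointwise,
\begin{equation}\label{pw}
|y_s|+P_s|\tilde\sigma_s|^2+s^{-2}P_s|\tilde\chi_s|^2\le C .
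\end{equation}
By Lemma \ref{ibp}, the function $y=\tilde e\cdot y_s$ satisfies
\[
\dot y=2s\Delta_xy+\dv_xP_sG+P_sH,\qquad G=\dot\chi_s\tilde\sigma_s-\tilde\chi_s\dot\sigma_s,\quad H=-2s^{-3}\chi_s\tilde\chi_s .
\]
The Cauchy--Schwarz inequality and \eqref{pw} give $|P_sG|^2\le CP_s(|\dot\chi_s|^2+|s\dot\sigma_s|^2)$. Hence $\|P_sG\|\le C\kappa$. Also $\|H\|_{L^1(\T)}\le2\kappa^2/s$. Multiply the equation by $\bar y$, integrate over $\T$, and use $|y|\le C$:
\[
\frac12\frac d{ds}\|y\|^2+2s\|\nabla_xy\|^2\le C\kappa\|\nabla_xy\|+C\frac{\kappa^2}s\le s\|\nabla_xy\|^2+C\frac{\kappa^2}s .
\]
Since $\|y\|^2\le C|Q_0|$ for all $s$, integration in $s$ proves the bound for $\nabla_xy_s$.

Next, $1-P_s=\dv_xT_s$, where $T_s=-\int_0^s2\rho\nabla_xP_\rho\,d\rho$ has norm at most $Cs$ on $L^2(\T)$. In particular $\sigma_s-y_s\to0$ in the sense of distributions as $s\to0$. Its $s$-derivative is $(1-P_s)\dot\sigma_s-2s\Delta_xy_s$. We may therefore take
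\[
\Xi_s=\int_0^s\big(T_\rho\dot\sigma_\rho-2\rho\nabla_xy_\rho\big)\,d\rho .
\]
Then $\|\Xi_s/s\|^2\le Cs^{-1}\int_0^s(\|\rho\dot\sigma_\rho\|^2+\|\rho\nabla_xy_\rho\|^2)\,d\rho$, and Fubini's theorem completes the proof.
\end{proof}

\subsection{Effective matrices}

For $Q\in\cF$ define the constant $N\times N$ matrix $B_Q$ by $B_Qe=\int\phi_Q\,\sigma_\ell^e\,dx$. We collect the quantities that should be small in one vector:
\[
\bm_Q=\Big(\ell^{-1}\chi_\ell^{e_k},\quad\sigma_\ell^{e_k}-B_Qe_k,\quad|Q|^{1/2}(B_Q-B_{Q'})\Big)_{1\le k\le N,\ Q'\in\cF,\ Q'\sim Q}.
\]
The three kinds of entries are measured in $L^2(Q^*)$, in $H^{-1}_Q$ and in the Euclidean norm. Thus $\bm_Q$ lies in a Hilbert space, whose norm we write $|\bm_Q|$.

\begin{lemma}[The effective matrices are of DKP type]\label{disc}
For $M\in\mathcal U$ we have $|B_Q|\le C$ and $\sum_{Q\in\cF}|\bm_Q|^2\le C|Q_0|$.
\end{lemma}

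\begin{proof}
The first bound follows from \eqref{uloc}. Let $\Theta_s$ be the sum over $e=e_1,\dots,e_N$ of
\[
|\chi_s/s|+|\dot\chi_s|+|s\dot\sigma_s|+|s\nabla_xy_s|+|\Xi_s/s|,
\]
and put $I_Q^2=\int_{\ell/4}^{4\ell}\|\Theta_s\|_{L^2(Q^*)}^2\,ds/s$. Cubes $Q^*$ of equal size have bounded overlap. So $\sum_\cF I_Q^2\le C|Q_0|$ by Lemma \ref{lcorr} and Proposition \ref{flux}. It suffices to show that $|\bm_Q|\le CI_Q$.

Choose $s\in[\ell,2\ell]$ with $\|\Theta_s\|_{L^2(Q^*)}\le CI_Q$. For $s'\in[\ell/4,4\ell]$, integrating $\dot\chi$ and $\dot\sigma$ gives
\begin{equation}\label{ss}
\ell^{-1}\|\chi_{s'}-\chi_\ell\|_{L^2(Q^*)}+\|\sigma_{s'}-\sigma_\ell\|_{L^2(Q^*)}\le CI_Q .
\end{equation}
With $s'=s$, this bounds $\ell^{-1}\chi_\ell$. If $c$ is the mean of $y_s$ on $Q^*$, then
\[
\sigma_\ell-c=(\sigma_\ell-\sigma_s)+\dv_x\Xi_s+(y_s-c).
\]
So $\|\sigma_\ell-c\|_{H^{-1}_Q}\le CI_Q$ by Poincar\'e's inequality. Testing with $\phi_Q$ gives $|Q|^{1/2}|B_Qe-c|\le CI_Q$, which bounds the second entry. Testing with $\phi_{Q'}$ and using \eqref{ss} with $s'=\ell(Q')$ gives $|Q|^{1/2}|B_{Q'}e-c|\le CI_Q$, which bounds the third.
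\end{proof}

Now let $A$ be admissible. Take for $M$ the periodic extension of $\cA(\cdot,z)|_{100Q_0}$. All the objects above become functions of $z$. Let $Z$ be the closed ball of radius $1+\sup|b|$ about the origin of $\R^{m+J}$.

\begin{proposition}[Uniformity in the parameter]\label{par}
There are $\gamma_Q\ge0$ with $\sum_\cF\gamma_Q^2|Q|\le C|Q_0|$ such that, for $Q\in\cF$ and $z\in Z$:
\begin{enumerate}
\item $|\nabla_z^j\bm_Q(z)|\le\gamma_Q|Q|^{1/2}$ for $0\le j\le2$, and $|\nabla_z^jB_Q(z)|\le C$ for $0\le j\le3$;
\item $B_Q(z)e\cdot e\ge\lambda-C\gamma_Q$ for every unit vector $e\in\R^N$;
\item $\sup_{2Q}|\chi_\ell^e(\cdot,z)|\le C(\eta+\eta^{-n/2}\gamma_Q)\ell$ for every such $e$ and every $\eta\in(0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $M\mapsto(\bm_Q)_{Q\in\cF}$ is holomorphic from $\mathcal U$ into a Hilbert space, and it is bounded by $C|Q_0|^{1/2}$. The set $\mathcal U$ contains the ball of radius $\lambda/2$ about each $\cA(\cdot,z)$. Put $k=m+J+2$. The map $z\mapsto\cA(\cdot,z)$ is of class $C^k$ into $L^\infty$. Cauchy's estimates and the chain rule give
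\[
\sum_{Q\in\cF}\sum_{j\le k}|\nabla_z^j\bm_Q(z)|^2\le C|Q_0|\qquad\text{for every }z.
\]
In the same way they give the bounds for $B_Q$. Integrate over $Z$, and apply the Sobolev embedding $H^k(Z)\subset C^2(Z)$ to each Hilbert-valued function $\bm_Q$. This proves (1) with $\gamma_Q=C|Q|^{-1/2}\|\bm_Q\|_{H^k(Z)}$.

The matrix $\cA(\cdot,z)$ is real, and hence so are $\chi=\chi^e_\ell$ and $\sigma=\sigma^e_\ell$. By \eqref{corr},
\[
B_Qe\cdot e=\int\phi_Q\,\sigma\cdot(e+\nabla_x\chi)+\ell^{-2}\int\phi_Q\chi^2+\int\chi\,\sigma\cdot\nabla_x\phi_Q .
\]
By Jensen's inequality the first term is at least $\lambda|e-\int\chi\nabla_x\phi_Q|^2\ge\lambda-C\gamma_Q$. The second is nonnegative. The third is $O(\gamma_Q)$ by \eqref{uloc}. This proves (2).

Finally, for $x\in2Q$, Moser's estimate \cite[Theorem 8.17]{GT} for \eqref{corr} gives
\[
|\chi(x)|\le C(\eta\ell)^{-n/2}\|\chi\|_{L^2(B(x,\eta\ell))}+C\eta\ell .
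\]
Together with (1), this proves (3).
\end{proof}

\section{An approximate Green function}\label{s4}

\subsection{Homogeneous solutions}

For a function $f$ on $\Sp$ put $\xi_f=(0,(1-a)f\theta+\nabla_\Sp f)\in\R^N$, so that $\nabla(r^{1-a}f)=r^{-a}\xi_f$. Given a matrix $B(\theta)$, split the vector $B\xi_f$ into horizontal, radial and angular parts:
\begin{equation}\label{split}
B\xi_f=(\mathbf h,\ \nu\theta+\mathbf v),\qquad\mathbf h\in\R^n,\quad\nu\in\R,\quad\mathbf v\perp\theta .
\end{equation}

\begin{lemma}[Solutions of unit flux]\label{sph}
Let $\mathcal B$ be a compact convex subset of $C^2(\Sp;\R^{N\times N})$ whose elements satisfy $B\xi\cdot\xi>0$ for $\xi\ne0$. For each $B\in\mathcal B$ there is $f_B\in C^2(\Sp)$ for which
\[
\dv_\Sp\mathbf v=0,\qquad\int_\Sp\nu\,d\theta=1 .
\]
Moreover $f_B\ge c>0$, $\|f_B\|_{C^2}\le C$ and $\|f_B-f_{B'}\|_{C^2}\le C\|B-B'\|_{C^2}$, with constants depending on $\mathcal B$ and $a$.
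\end{lemma}

\begin{proof}
If $m=1$, take $f_B=((1-a)B_{NN})^{-1}$. Let $m\ge2$. Then $\mathcal L_Bf=\dv_\Sp\mathbf v$ is a second order elliptic operator on a closed connected manifold, and it has index zero. Its adjoint has no term of order zero. By the strong maximum principle, the kernel of the adjoint consists of the constants. So $\ker\mathcal L_B$ is spanned by a single function $f$, and the range of $\mathcal L_B$ consists of the functions of mean zero.

If $f$ changed sign, some smooth $k>0$ would be orthogonal to $f$. Then $\mathcal L_B^*g=k$ would have a solution, which is impossible at a maximum point of $g$. So we may assume $f\ge0$, and then $f>0$ by Harnack's inequality. Since $\int\mathbf v\cdot\nabla_\Sp\log f=0$,
\[
(1-a)\int_\Sp\nu\,d\theta=\int_\Sp\frac{B\xi_f\cdot\xi_f}f\,d\theta>0 .
\]
We can therefore normalize $f$ as required.

It follows that $f\mapsto(\mathcal L_Bf,\int\nu)$ is an isomorphism from $C^{2,1/2}(\Sp)$ onto the product of $\R$ with the mean zero functions in $C^{1/2}(\Sp)$. This isomorphism is a bounded linear function of $B\in C^2$. Hence $f_B$, the preimage of $(0,1)$, depends smoothly on $B$ near $\mathcal B$. The estimates follow because $\mathcal B$ is compact and convex.
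\end{proof}

\subsection{The construction}

Let
\[
U=\{X\in\Omega:\ x\in\operatorname{int}2Q_0,\ \eps/2<r<2R\}.
\]
Every $Q$ for which $W_Q$ meets $U$ belongs to $\cF$. Thus $\sum_\cF\psi_Q=1$ on $U$.

\begin{proposition}[Approximate Green function]\label{green}
Let $A$ be admissible. There is $\Phi\in H^1(U)$ such that
\begin{equation}\label{size}
\Phi\approx r^{1-a}\ \text{ on }U,\qquad\|1_U\nabla\Phi\|_Q\le C\ell^{-a}\ \text{ for }Q\in\cF,
\end{equation}
and such that, for every $F\in H^1(U)$ with compact support in $U$,
\begin{equation}\label{key}
\Big|\int wA\nabla\Phi\cdot\nabla F\,dX\Big|\le C|Q_0|^{1/2}\Big(\int|\nabla F|^2\,r\,d\mu\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Definition of $\Phi$.} Let $b_Q$ be a value of $b$ on $W_Q$. By Definition \ref{adm} there is a Carleson sequence $\beta_Q$ with
\begin{equation}\label{frz}
|A-\cA(x,\theta,b_Q)|\le\beta_Q\ \text{ a.e.\ on }W_Q,\qquad|b_Q-b_{Q'}|\le\beta_Q+\beta_{Q'}\ \text{ if }Q\sim Q'.
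\end{equation}
Let $\tau_Q$ be the sum of $\beta_{Q'}+\gamma_{Q'}$ over all $Q'\in\cF$ with $Q'\sim Q$. Then
\begin{equation}\label{tau}
\sum_{Q\in\cF}\tau_Q^2|Q|\le C|Q_0| .
\end{equation}

Call $Q\in\cF$ \emph{good} if $\gamma_Q\le\delta$, where $\delta>0$ is chosen below, and \emph{bad} otherwise. For good $Q$, evaluate the objects of Section \ref{s3} at $z=(\theta,b_Q)$ and set
\[
\hat B_Q(\theta)=B_Q(z),\qquad\chi_Q^k(x,\theta)=\chi_\ell^{e_k}(x,z),\qquad\sigma_Q^k(x,\theta)=\sigma_\ell^{e_k}(x,z).
\]
For bad $Q$ set $\hat B_Q=\mathrm{Id}$, $\chi_Q^k=0$ and $\sigma_Q^k=e_k$.

If $\delta$ is small, Proposition \ref{par} shows that every $\hat B_Q$ is elliptic with constant $\lambda/2$ and has $C^3$ norm at most $C_0$, where $C_0$ does not depend on $\delta$. Let $\mathcal B$ be the closure in $C^2$ of the set of all such matrices. Define $g_Q=r^{1-a}f_{\hat B_Q}(\theta)$ by Lemma \ref{sph}, and put
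\[
\Phi_Q=g_Q+\chi_Q^k\,\partial_kg_Q,\qquad\Phi=\sum_{Q\in\cF}\psi_Q\Phi_Q .
\]
Here and below, $k$ is summed from $n+1$ to $N$.

On $W_Q$ we have $g_Q\approx\ell^{1-a}$ and $|\nabla g_Q|+\ell|\nabla^2g_Q|\le C\ell^{-a}$. In Proposition \ref{par}(3), choose first $\eta$ and then $\delta$ so small that $|\chi_Q^k\partial_kg_Q|\le g_Q/2$ on $W_Q$. Then $\Phi\approx r^{1-a}$ on $U$. From now on $\delta$ is fixed.

For $Q\sim Q'$ in $\cF$ we have $\|\hat B_Q-\hat B_{Q'}\|_{C^2}\le C\tau_Q$. If both cubes are good, this follows from Proposition \ref{par}(1) and \eqref{frz}. Otherwise it holds because $\tau_Q\ge\delta$. By Lemma \ref{sph},
\begin{equation}\label{nb}
\|f_{\hat B_Q}-f_{\hat B_{Q'}}\|_{C^2}+\|\hat B_Q-\hat B_{Q'}\|_{C^2}\le C\tau_Q .
\end{equation}

\emph{Step 2. The two-scale expansion.} We have
\[
\nabla\Phi_Q=(e_k+\nabla_x\chi_Q^k)\,\partial_kg_Q+E_Q,\qquad E_Q=\partial_kg_Q\,\nabla_t\chi_Q^k+\chi_Q^k\,\nabla\partial_kg_Q .
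\]
Since $\chi_Q^k$ depends on $t$ only through $\theta$, Proposition \ref{par}(1) gives $\|E_Q\|_Q\le C\ell^{-a}\min(\gamma_Q,1)$. With \eqref{uloc}, this proves the gradient bound in \eqref{size}.

On $U$ we have $\sum_{Q'}\nabla\psi_{Q'}=0$. So, on $U\cap W_Q$,
\[
\sum_{Q'}\Phi_{Q'}\nabla\psi_{Q'}=\sum_{Q'\sim Q}\big(g_{Q'}-g_Q+\chi_{Q'}^k\partial_kg_{Q'}\big)\nabla\psi_{Q'} .
\]
By \eqref{nb} and Proposition \ref{par}(1), the right side has norm $\|\cdot\|_Q$ at most $C\ell^{-a}\tau_Q$. Also
\[
\|A(e_k+\nabla_x\chi_Q^k)-\sigma_Q^k\|_Q\le C\tau_Q .
\]
For good cubes this follows from \eqref{frz} and \eqref{uloc}, and for bad cubes from $\tau_Q\ge\delta$. Put $Y_Q^k=\sigma_Q^k-\hat B_Qe_k$. We have shown that, on $U$,
\begin{equation}\label{dec}
A\nabla\Phi=\mathcal E+\sum_Q\psi_Q\,\partial_kg_Q\,Y_Q^k+\sum_Q\psi_Q\hat B_Q\nabla g_Q,\qquad\|1_U\mathcal E\|_Q\le C\ell^{-a}\tau_Q .
\end{equation}

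By density we may assume that $F\in C_c^\infty(U)$. Put $d_Q=\ell\|\nabla F\|_Q$, so that $\sum_Qd_Q^2|Q|\le C\int|\nabla F|^2r\,d\mu$. By \eqref{tau} and the Cauchy--Schwarz inequality, it is enough to show that each of the three terms in \eqref{dec} contributes at most
\begin{equation}\label{goal}
C\sum_{Q\in\cF}\tau_Q\,d_Q\,|Q|
\end{equation}
to the integral in \eqref{key}. For $\mathcal E$ this is immediate, because $w\,dX=r^ad\mu$.

\emph{Step 3. The oscillating term.} It vanishes for bad cubes. Fix a good cube $Q$ and an index $k$. Write $Y=Y_Q^k$, $\chi=\chi_Q^k$ and $\zeta=\psi_Qw\,\partial_kg_Q$. The function $\zeta$ has compact support in $W_Q$, and
\[
|\zeta|+\ell|\nabla\zeta|+\ell^2|\nabla_x\nabla\zeta|\le C\ell^{1-m}.
\]
Let $\tilde F$ be $F$ minus its mean on $W_Q$. Since $\hat B_Q$ does not depend on $x$, \eqref{corr} gives $\dv_xY=\ell^{-2}\chi$. Therefore
\[
\int\zeta Y\cdot\nabla F\,dX=-\int\big(\ell^{-2}\chi\,\zeta+\zeta\dv_tY+Y\cdot\nabla\zeta\big)\tilde F\,dX .
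\]
For each fixed $t$ with $\ell/4<|t|<2\ell$, Proposition \ref{par}(1) gives
\[
\ell^{-1}\|\chi\|_{L^2(Q^*)}+\ell\|\nabla_tY\|_{H^{-1}_Q}+\|Y\|_{H^{-1}_Q}\le C\gamma_Q|Q|^{1/2}.
\]
So the integral in $x$ is at most
\[
C\gamma_Q|Q|^{1/2}\ell^{-m}\big(\|\tilde F(\cdot,t)\|_{L^2(2Q)}+\ell\|\nabla_xF(\cdot,t)\|_{L^2(2Q)}\big).
\]
Integrate in $t$ and use Poincar\'e's inequality on the connected set $W_Q$. The result is at most $C\gamma_Qd_Q|Q|$, as \eqref{goal} requires.

\emph{Step 4. The effective term.} Let $\mathbf h_Q,\nu_Q,\mathbf v_Q$ be given by \eqref{split} for $\hat B_Q$ and $f_{\hat B_Q}$. Put $\mathbf h=\sum\psi_Q\mathbf h_Q$, and define $\nu$ and $\mathbf v$ in the same way. The last term of \eqref{dec} contributes
\[
\int\big(\mathbf h\cdot\nabla_xF+\nu\,\partial_rF+r^{-1}\mathbf v\cdot\nabla_\Sp F\big)\,dx\,dr\,d\theta .
\]
The functions $\psi_Q$ do not depend on $\theta$. Hence $\dv_\Sp\mathbf v=0$, and the third term integrates to zero. By \eqref{nb} and $\sum\nabla\psi_{Q'}=0$,
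\begin{equation}\label{hn}
r|\nabla_{x,r}\mathbf h|+r|\nabla_{x,r}\nu|\le C\tau_Q\qquad\text{on }U\cap W_Q .
\end{equation}
For the first term, insert $1=\partial_rr$ and integrate by parts in $r$ and then in $x$:
\[
\int\mathbf h\cdot\nabla_xF\,d\mu=-\int r\,\partial_r\mathbf h\cdot\nabla_xF\,d\mu+\int r\,(\dv_x\mathbf h)\,\partial_rF\,d\mu .
\]
By \eqref{hn}, this is bounded by \eqref{goal}.

For the second term we use the normalization of the flux. On $U$ we have $\int_\Sp\nu\,d\theta=1$, so $\partial_r\nu$ has mean zero on each sphere. If $\bar F(x,r)$ is the mean of $F$ over $\Sp$, then
\[
\int\nu\,\partial_rF\,d\mu=-\int\partial_r\nu\,(F-\bar F)\,d\mu .
\]
This vanishes if $m=1$. If $m\ge2$, Poincar\'e's inequality on the sphere gives $\int_\Sp|F-\bar F|\,d\theta\le Cr\int_\Sp|\nabla F|\,d\theta$. With \eqref{hn}, we again obtain \eqref{goal}.
\end{proof}

\section{Proof of the square function bound}\label{s5}

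\begin{proof}[Proof of Theorem \ref{cme}]
We may assume that $u$ is real, that $|u|\le1$, and, by covering, that the cube is the dyadic cube $Q_0$. The matrix $A^T$ is admissible. Let $\Phi$ be given by Proposition \ref{green} for $A^T$.

Choose $\Psi\in C_c^\infty(U)$ with $0\le\Psi\le1$, with $\Psi=1$ when $x\in Q_0$ and $\eps\le r\le R$, and with
\[
|\nabla\Psi|\le CR^{-1}+C\eps^{-1}1_{\{\eps/2<r<\eps\}}.
\]
The cubes of a given size in $\cF$ have total measure at most $C|Q_0|$. Using \eqref{size}, we obtain
\begin{equation}\label{cut}
\int|\nabla\Psi|^2r\,d\mu\le C|Q_0|,\qquad\int w|\nabla\Phi||\nabla\Psi|\,dX\le C\sum_{Q\in\cF}\ell|Q|\sup_{W_Q}|\nabla\Psi|\le C|Q_0|.
\end{equation}

Put $I=\int\Psi^2|\nabla u|^2r\,d\mu$, which is finite, and let $F=u^2\Psi^2$. Then $\int|\nabla F|^2r\,d\mu\le C(I+|Q_0|)$. The function $u\Psi^2\Phi$ lies in $H^1$ and has compact support in $\Omega$. Testing the equation with it gives
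\begin{align*}
\int w\,\Psi^2\Phi\,A\nabla u\cdot\nabla u\,dX
={}&-\frac12\int wA^T\nabla\Phi\cdot\nabla F\,dX+\int w\,u^2\Psi\,A^T\nabla\Phi\cdot\nabla\Psi\,dX\\
&-2\int w\,u\Psi\Phi\,A\nabla u\cdot\nabla\Psi\,dX .
\end{align*}
Since $w\Phi\,dX\approx r\,d\mu$, the left side is at least $cI$. By \eqref{key} and \eqref{cut}, the right side is at most $C|Q_0|^{1/2}(I+|Q_0|)^{1/2}$. Hence $I\le C|Q_0|$. Now let $\eps\to0$ and recall that $r\,d\mu=|t|^{2-m}dX$.
\end{proof}

\section{Absolute continuity and the Dirichlet problem}\label{s6}

\subsection{Proof of Theorem \ref{main}}

The next lemma is the argument of \cite{KKiPT}. We include it so that all $m$ and $a$ are covered.

\begin{lemma}[Sets of small elliptic measure]\label{small}
There is $\delta_0>0$ such that, if $Q$ is dyadic and $E\subset Q$ is a Borel set with $\omega^{X_Q}(E)\le\delta_0$, then $|E|\le|Q|/2$.
\end{lemma}

\begin{proof}
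We will choose small numbers $\eta$ and $\varsigma$, then a large integer $k$, and then $\delta_0$. Write $\omega=\omega^{X_Q}$. If $\delta_0$ is small, there is a relatively open set $O$ with $E\subset O\subset Q$ and $\omega(O)<\varsigma^k\omega(Q)$.

For $1\le j\le k$, let $\mathcal S_j$ be the family of maximal dyadic cubes $P\subset Q$ with $\omega(O\cap P)>\varsigma^{k+1-j}\omega(P)$. Let $O_j$ be their union. Then $O\subset O_{j+1}\subset O_j$. By maximality and doubling, $\omega(O\cap P)\le C\varsigma^{k+1-j}\omega(P)$ for $P\in\mathcal S_j$. For $j<k$ it follows that $\omega(O_{j+1}\cap P)\le C\varsigma\,\omega(P)$. So the families $\mathcal S_j$ are disjoint when $\varsigma$ is small, and Lemma \ref{em}(3) gives $\omega^{X_P}(O_{j+1}\cap P)\le C\varsigma$.

Choose two distinct children $P^\pm$ of each $P$, and put
\[
S=\bigcup_{j<k}\ \bigcup_{P\in\mathcal S_j}(P^+\setminus O_{j+1}),\qquad u(X)=\omega^X(S).
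\]
Let $P\in\mathcal S_j$ with $j<k$. Then $S\cap(P\setminus O_{j+1})=P^+\setminus O_{j+1}$. Put $X^\pm=(x_{P^\pm},\eta\ell(P)\theta_0)$. Lemma \ref{em}(2) and Harnack's inequality give
\[
1-u(X^+)\le C\eta^{\alpha_0}+C_\eta\varsigma,\qquad u(X^-)\le C\eta^{\alpha_0}+C_\eta\varsigma .
\]
Fix $\eta$ and then $\varsigma$ so that $u(X^+)-u(X^-)\ge1/2$. Let $V_P=\{X\in\Omega:x\in P,\ \eta\ell(P)/2<r<\ell(P)\}$. The inequalities of Moser and Poincar\'e give $\int_{V_P}|\nabla u|^2r\,d\mu\ge c|P|$. The sets $V_P$ have bounded overlap. By Theorem \ref{cme},
\[
(k-1)|E|\le\sum_{j<k}\sum_{P\in\mathcal S_j}|P|\le C|Q|,
\]
with $C$ independent of $k$. Take $k\ge2C+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a dyadic cube $Q_0$ and let $\omega=\omega^{X_{Q_0}}$. Suppose that $Q\subset Q_0$ is dyadic, $E\subset Q$ and $|E|<|Q|/2$. Lemma \ref{small} applied to $Q\setminus E$, together with Lemma \ref{em}(3), gives $\omega(E)\le(1-c\delta_0)\omega(Q)$.

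Let $K=2^{n+2}$. For $j\ge1$, let $E_j$ be the union of the maximal dyadic cubes $Q\subset Q_0$ with $\omega(Q)/|Q|>K^j/|Q_0|$. Each of these cubes satisfies $|E_{j+1}\cap Q|\le|Q|/4$. Hence $\omega(E_j)\le(1-c\delta_0)^{j-1}$. On $Q_0\setminus E_j$ we have $d\omega\le K^j|Q_0|^{-1}dx$. So $\omega$ is absolutely continuous on $Q_0$, and \eqref{rh} holds for $Q_0$ whenever $K^{q-1}(1-c\delta_0)<1$. Other cubes and poles follow by covering and Harnack's inequality.

Let $X=(y,t)$ with $|y-x|<|t|$, and let $Q$ be the cube with center $x$ and side $16|t|$. By Lemma \ref{em}(2) and Harnack's inequality, $\omega^X\le C\omega^{X_Q}$, and $\omega^X\le C2^{-j\alpha_0}\omega^{X_{2^jQ}}$ on $2^jQ\setminus2^{j-1}Q$ for $j\ge1$. H\"older's inequality and \eqref{rh} give
\[
\int|f|\,d\omega^X\le C\sum_{j\ge0}2^{-j\alpha_0}\Big(\frac1{|2^jQ|}\int_{2^jQ}|f|^{q'}\Big)^{1/q'}\le C\big(\mathcal M|f|^{q'}\big)^{1/q'}(x),
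\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. This proves $\|N_*u\|_p\le C_p\|f\|_p$ for $p>q'$. The other assertions hold for $f\in C_c(\R^n)$ by Lemma \ref{em}(1). They extend to $L^p$ by density and the maximal estimate.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{alg}]
Choose a smooth function $0\le\vartheta\le1$ on $\R^{N\times N}$ that equals $1$ on the matrices satisfying \eqref{ell}, and is supported in those satisfying \eqref{ell} with constants $\lambda/2$ and $2\Lambda$. Put
\[
\Pi(M)=\vartheta(M)M+(1-\vartheta(M))\mathrm{Id},\qquad\cA(x,\theta,b)=\Pi\Big(\sum_jb_jA_j(x)\Big).
\]
Then $\cA$ is uniformly elliptic, its derivatives in $(\theta,b)$ are bounded, and $A(X)=\cA(x,\theta,b(X))$. So $A$ is admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{graph}]
A bi-Lipschitz change of variables preserves weak solutions and transports elliptic measure. So it suffices to pull the operator back to one of the form \eqref{op} with an admissible matrix. If $D=|t-\varphi(x)|$, the map $(x,t)\mapsto(x,t+\varphi(x))$ produces a $t$-independent matrix, and we are done.

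Let $D=D_\alpha$. We use two known facts.

(a) Let $\mathcal K$ be the set of kernels with $\int k=0$ and $|k(y)|+|\nabla k(y)|\le(1+|y|)^{-n-\alpha}$. For $g\in L^\infty(\R^n)$, the numbers $\sup_{k\in\mathcal K}|\int k(y)g(x_Q+\ell y)\,dy|$ form a Carleson sequence. This is the localized form of the $L^2$ bound for Wilson's intrinsic square function \cite{W}.

(b) For a cube $P$ let $\beta_\varphi(P)=\ell(P)^{-1}\inf_{\mathcal P}(|P|^{-1}\int_P|\varphi-\mathcal P|^2)^{1/2}$, the infimum being over affine maps. Then $\beta_\varphi(CQ)$ is a Carleson sequence for each fixed $C$ \cite{Do}. Passing to the $i$-th ancestor of $Q$, and using that $\beta_\varphi$ is bounded, shows that $\beta_\varphi(2^iQ^*)$ has Carleson constant at most $C(1+i)$.

Let $g_s$ denote the mollification of a function $g$ at scale $s$, by a smooth even probability density supported in the unit ball. Fix $0<\eta<1$ with $\eta\operatorname{Lip}\varphi\le1/4$. The map of Dahlberg, Kenig and Stein,
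\[
\rho(x,t)=(x,\ t+\varphi_{\eta r}(x)),
\]
is bi-Lipschitz from $\Omega$ onto our domain, and it does not move $x$. Write $d\mathcal H^n=\jmath(x)\,dx$ on $\Gamma$, and put
\[
b=(b_1,b_2,b_3)=\big(\nabla\varphi_{\eta r}(x),\ \partial_r[\varphi_{\eta r}(x)],\ \jmath_{\eta r}(x)\big).
\]
Each entry of $b$ is a smooth average of $\nabla\varphi$ or $\jmath$ at scale $\eta r$. So $b$ is of DKP type, by (a). The pulled back operator has the form \eqref{op}, with matrix
\begin{equation}\label{pull}
h^{-(a+1-m)/\alpha}\,|\det T|\,T^{-1}A(x)T^{-T},\qquad T=\begin{pmatrix}\mathrm{Id}&0\\b_1&\mathrm{Id}+b_2\otimes\theta\end{pmatrix},
\end{equation}
where $h=(r^{-1}D_\alpha\circ\rho)^{-\alpha}\approx1$.

It remains to approximate $h$. Let $G(y,v)=(|y|^2+|v|^2)^{-(n+\alpha)/2}$ and $\Delta(y)=r^{-1}(\varphi(x+ry)-\varphi_{\eta r}(x))$. Then
\[
h(X)=\int G(y,\theta-\Delta(y))\,\jmath(x+ry)\,dy .
\]
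Both $\Delta(y)$ and $b_1y$ have length at most $1/4+|y|\operatorname{Lip}\varphi$. So $|y|+|\theta-v|\ge c(1+|y|)$ for all $v$ on the segment joining them. For $X\in W_Q$, replacing $\Delta(y)$ by $b_1y$ therefore changes $h$ by at most
\[
C\int\frac{|\Delta(y)-b_1y|}{(1+|y|)^{n+\alpha+1}}\,dy\le C\sum_{j\ge0}2^{-j\alpha}\sum_{i\le j}\beta_\varphi(2^iQ^*).
\]
Here we used that $\Delta(y)=b_1y$ when $\varphi$ is affine, and we compared the best affine approximations on consecutive cubes $2^iQ^*$. By (b), the right side is a Carleson sequence.

After this replacement, the integral differs from $b_3H(\theta,b_1)$, where $H(\theta,b_1)=\int G(y,\theta-b_1y)\,dy$, by an integral of $\jmath$ against a bounded multiple of a kernel in $\mathcal K$, rescaled to $Q$. By (a), we conclude that $\sup_{W_Q}|h-b_3H(\theta,b_1)|$ is a Carleson sequence.

Substitute $b_3H(\theta,b_1)$ for $h$ in \eqref{pull}. The resulting matrix is smooth in $(\theta,b)$ and elliptic, uniformly in $x$, near the compact set
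\[
\theta\in\Sp,\qquad|b_1|\le\operatorname{Lip}\varphi,\qquad|b_2|\le1/4,\qquad1\le b_3\le\|\jmath\|_\infty .
\]
Join it to the identity by a cutoff in $(\theta,b)$. This gives a family $\cA$ as in Definition \ref{adm}, so \eqref{pull} is admissible.
\end{proof}

\end{document}
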